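\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}\newcommand{\la}{\lambda}\newcommand{\om}{\omega}
\newcommand{\re}{{\rm Re}\,}\newcommand{\im}{{\rm Im}\,}
\newcommand{\cL}{{\cal L}}\newcommand{\cE}{{\cal E}}\newcommand{\cS}{{\cal S}}
\newcommand{\sw}{{\sf w}}\newcommand{\fm}{{\mathfrak m}}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\newcommand{\head}[1]{\begin{center}{\bf #1}\end{center}}
\begin{document}

\begin{center}{\bf\large Formulas for Joint Probabilities for ASEP and for\\[.7ex]
the KPZ Equation with General Initial Data}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Tracy and Widom found integral formulas for the joint probabilities of consecutive particles in the asymmetric simple exclusion process, and left open whether such formulas can be carried to the KPZ limit. We obtain a series for arbitrary particles, and estimate a smoothed form of it uniformly in the asymmetry and the initial configuration. Its weakly asymmetric limit is a convergent series for the joint distributions of the KPZ equation, at any one time, for every compactly supported initial measure.
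\end{abstract}

\head{I. Introduction}

In the {\it asymmetric simple exclusion process} (ASEP) particles on $\Z$ attempt jumps to the right at rate $p$ and to the left at rate $q=1-p$, and attempts onto occupied sites fail. We write $x_1(t)<x_2(t)<\cdots$ for the positions and $Y$ for the initial configuration.

Building on their one-particle formulas \cite{TW1}, Tracy and Widom \cite{TW2} expressed the joint probability for consecutive particles $x_n(t),\ldots,x_m(t)$ as a sum of contour integrals. They found no simplification for particles that are not consecutive. They regarded their result as a first step toward joint distributions for the KPZ equation, whose exponential solves the stochastic heat equation
\be\partial_TZ=\tfrac12\,\partial_X^2Z+Z\,\dot W.\label{she}\ee

For the totally asymmetric process and the KPZ fixed point there are now formulas for general initial data \cite{MQR,LL}, and ASEP is known to converge to the fixed point by arguments that need no joint formulas for ASEP \cite{QS,ACH}. For (\ref{she}) the published distribution formulas concern special initial data, such as the delta function \cite{ACQ,SS} or the exponential of a Brownian motion \cite{BCFV}. For several points and delta initial data there are replica computations \cite{PS}. Dimitrov \cite{D} proved a two-point formula for the stochastic six-vertex model, under restrictions on the parameters that exclude the limit (\ref{she}).

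Our main result, Theorem 5, is a convergent series for
\[\E\exp\Big(-\int Z(T,X)\,f(dX)\Big)\]
for every $T>0$, where $Z(0,\cdot)$ and $f$ are arbitrary compactly supported positive measures. No smoothness, discreteness or smallness is assumed. The series is the limit of one for ASEP.

The paper is arranged as follows. In Sec.~II we construct eigenfunctions of the ASEP generator. In Sec.~III we expand the transition probabilities in them (Theorem 1), and in Sec.~IV we deduce the joint distribution of arbitrary particles (Theorem 2).

The main difficulty is convergence in the limit. The weight in the $k$th term is of size $e^{-ck^{5/3}}$, while direct bounds on the eigenfunctions lose $e^{Ck^2}$. In Sec.~V we reduce the loss to $e^{Ck^{13/8}}$ (Theorem 3). We use harmonic measure in a slit plane to move most of the variables to the real axis, where the norms of the relevant operators are known exactly. In Sec.~VI this gives a uniform bound on the series (Theorem 4). The limit is taken in Secs.~VII and VIII.

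We assume throughout that $0<p<q$ and that $Y$ has a smallest element and contains all large integers. Other $Y$, and initial measures without compact support, are reached only as limits of our series.

\head{II. Eigenfunctions}

Set $\tau=p/q=e^{-\ep}$, $\gamma=q-p$ and $(x)_n=\prod_{0\le j<n}(1-\tau^jx)$. Every contour integral carries a factor $1/2\pi i$.

A {\it height function of width} $d$ is a map $N:\Z\to\Z$ whose increments $\eta_x=N(x)-N(x-1)$ lie in $\{0,1\}$, with $\eta_x=0$ for $x\le-d$ and $\eta_x=1$ for $x>d$. The configuration $Y$ has height function $\#\{y\in Y:y\le x\}$, and $x_m(t)\le x$ means $N_t(x)\ge m$. The {\it wedges} are $N_{y,c}(x)=c+(x-y)_+$. The generator is $\cL=\sum\cL_x$, where $\cL_x$ changes $(\eta_x,\eta_{x+1})$ from $01$ to $10$ at rate $q$, and back at rate $p$.

For $z=(z_1,\ldots,z_k)$ and $w=(w_1,\ldots,w_k)$ put
\[U=\prod_i\frac{z_i}{w_i},\qquad R(u)=\prod_i\frac{1+uz_i}{1+uw_i},\qquad K(z,w)=\prod_{i,j}\frac1{(w_j/z_i)_\infty}.\]
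On symmetric functions of $z$ let $A_{\alpha,\beta}$ be multiplication by $\prod(\alpha+\beta/z_i)$, and let
\[B_{\alpha,\beta}=\prod_j(\alpha+\beta z_j)\Big[1-\sum_i\frac{\beta}{\alpha+\beta z_i}\,\Sigma_i\Big],\qquad
\Sigma_if=z_i\prod_{j\ne i}\frac{z_i}{z_i-z_j}\;f(\ldots,z_i/\tau,\ldots).\]
Partial fractions give
\be B_{\alpha,\beta}K(\cdot,w)=\prod_j(\alpha+\beta w_j)\,K(\cdot,w).\label{BK}\ee
For a word $\sw$ in these letters, $\langle\sw\rangle=K^{-1}\sw K$ is a Laurent polynomial in $z,w$. We define
\be W_N(z,w)=\prod_i\frac{z_i^{N(d)}\,w_i^{-N(-d)}}{(1+z_i)^d(1+w_i)^d}\;\langle T_d\,T_{d-1}\cdots T_{1-d}\rangle,\label{W}\ee
where $T_x=A_{1,1}$ if $\eta_x=1$ and $T_x=B_{1,1}$ if $\eta_x=0$. This is unchanged when $d$ is increased. For the wedge $N_{y,c}$ it equals $U^cR(1)^{-y}$.\footnote{The operators are those of the $q$-boson chain, written in separated variables in the manner of Sklyanin. Exchange relations like (\ref{ex}) below are familiar \cite{CGW,BBW}, and the $W_N$ are close relatives of the spin $q$-Whittaker polynomials \cite{BW}.}

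We shall use the $q$-Whittaker polynomials $P_\kappa$ with base $\tau$, indexed by integers $\kappa_1\ge\cdots\ge\kappa_k$. See \cite[Ch.~VI]{M} and \cite[Sec.~3.1]{BC}. Their coefficients are nonnegative. With
\[b_\kappa^{-1}=(\tau)_\infty\prod_{i<k}(\tau)_{\kappa_i-\kappa_{i+1}},\qquad dm(v)=\frac{(\tau)_\infty^k}{k!}\prod_{i\ne j}(v_i/v_j)_\infty\prod_i\frac{dv_i}{v_i},\]
they satisfy
\be\oint P_\kappa(v)P_{\kappa'}(1/v)\,dm(v)=\frac{\delta_{\kappa\kappa'}}{b_\kappa},\qquad
P_\kappa(z)\prod_i(1+z_i)=\sum_{\kappa'}\psi_{\kappa'/\kappa}P_{\kappa'}(z),\label{pieri}\ee
\be\sum_\kappa(\tau^{c-\kappa_1+1})_\infty\,b_\kappa P_\kappa(z)P_\kappa(1/w)=U^cK(z,w)\qquad(|w_j|<|z_i|).\label{cauchy}\ee
In the second formula $\kappa'-\kappa\in\{0,1\}^k$, and $\psi_{\kappa'/\kappa}$ is the product of $1-\tau^{\kappa_i-\kappa_{i+1}}$ over those $i$ for which $\kappa_{i+1}$ increases and $\kappa_i$ does not.

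Let $\cal H$ be the Hilbert space with orthogonal basis $\{P_\kappa:\kappa_1\le0\}$ and $\|P_\kappa\|^{-2}=b_\kappa(\tau^{1-\kappa_1})_\infty$. By (\ref{cauchy}) its reproducing kernel is given by $K$, so (\ref{BK}) says that $B_{\alpha,\beta}$ is the transpose of $A_{\alpha,\beta}$. If $\varphi$ is analytic and bounded for $|v|\ge1$, then multiplication by $\prod\varphi(z_i)$ satisfies
\be\Big\|\prod_i\varphi(z_i)\Big\|\le\sup_{|v|=1}|\varphi(v)|^k.\label{norm}\ee
Indeed, this operator preserves the span of $\{P_\kappa:\kappa_1<-j\}$, so it obeys the bound in the $L^2(dm)$ norm of each quotient by such a span. The squared norm of $\cal H$ is a positive combination of these squared norms, $0\le j\le\infty$.

Now attach a variable $u_x$ to each site, take $T_x=A_{u_x,1}$ or $B_{1,u_x}$, and set
\[\Phi_\eta(u)=\prod_iz_i^{|\eta|}\prod_{i,x}(1+u_xw_i)^{-1}\,\langle T_d\cdots T_{1-d}\rangle,\qquad|\eta|=N(d)-N(-d).\]
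Then $W_N=U^{N(-d)}R(1)^{-d}\,\Phi_\eta(1,\ldots,1)$. For the sorted configuration $0\cdots01\cdots1$, $\Phi_\eta$ is the product of $R(u_x)$ over the occupied sites. The operators $A_{u',1}B_{1,u}$ and $B_{1,u'}A_{u,1}$ both have the form
\[\prod_j\frac{(1+uz_j)(1+u'z_j)}{z_j}\Big[1-\sum_i\frac{c+uu'z_i}{(1+uz_i)(1+u'z_i)}\,\Sigma_i\Big],\]
with $c=u$ and $c=\tau u'$ respectively. Letters of the same kind commute. Hence, for the variables at sites $x$ and $x+1$,
\be\Phi(\ldots,u',u,\ldots)=\Big(1+\frac{u-u'}{qu-pu'}\,\cL_x\Big)\Phi(\ldots,u,u',\ldots).\label{ex}\ee
This has three consequences.

(a) $\Phi_\eta$ is obtained from the sorted product by at most $d^2$ operators
\[f\mapsto f+\frac{u-\tau u'}{u-u'}\,\big(f(u',u)-f(u,u')\big).\]
So $W_N$ depends only on $U$ and the function $R$. In particular, equal entries of $z$ and $w$ cancel.

(b) Move one variable $u$ from far left to far right, the others being 1. As formal power series in $u-1$,
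\be\cS_uW=\frac{R(u)}{R(1)}\,W,\qquad\cS_u=\cdots(1+b\cL_1)(1+b\cL_0)(1+b\cL_{-1})\cdots,\quad b=\frac{u-1}{qu-p}.\label{sweep}\ee
The first-order term is
\[\cL W=\cE\,W,\qquad\cE=\gamma\sum_i\Big(\frac1{1+w_i}-\frac1{1+z_i}\Big).\]

(c) Call $(z_0,w_0)=(\tau u,u)$ a {\it unit pair}, and put $\xi=(1+\tau u)/(1+u)$. Adjoin this pair to $(z,w)$. Add an empty site on the left with variable $-1/\tau u$, and move that variable to the right end by (\ref{ex}). Terms in which the last site is occupied vanish, since the new $R$ vanishes at $-1/\tau u$. In the other terms $\Phi_{\eta'0}$ is $\tau^{|\eta|}$ times the function $\Phi_{\eta'}$ for $(z,w)$ alone. For sorted $\eta'$ this follows from the same move applied to sorted $\eta$, and then it follows for all $\eta'$ from (\ref{ex}). Thus
\be W_N((z,\tau u),(w,u))=\tau^{N(d)}\xi^{-d}\sum_{N'}c_{N'}W_{N'}(z,w),\label{row}\ee
where $N-1\le N'\le N$, $N'(\pm d)=N(\pm d)$, and $\sum|c_{N'}|\le(1+2|1-\xi|+2|1-\xi/\tau|)^{2d}$.

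\head{III. The transition probabilities}

For two height functions let $\Delta(x)=N(x)+N'(-x)$ and\footnote{This is the Gibbs weight of the Hall--Littlewood line ensemble \cite{CD}.}
\[D(N,N')=\prod_{x:\,\Delta(x)<\Delta(x-1)}\big(1-\tau^{\Delta(x-1)}\big).\]
It lies in $[0,1]$ and is nonzero exactly when $\Delta\ge0$. It is symmetric, since $\Delta$ crosses each level equally often in the two directions. For a wedge,
\[D(N,N_{-x,c})=(\tau^{N(x)+c+1})_\infty.\]

{\it Step 1}. Applying $\cL_x$ to $D$ in $N$ is the same as applying $\cL_{-x}$ in $N'$. Both give zero unless $N(x)$ and $N'(-x)$ can both change. In that case let $n=\Delta(x\pm1)$. The two steps at $x$ contribute $1-\tau^n$ if both heights are in their lower positions, $1-\tau^{n+1}$ if both are in their upper positions, and 1 otherwise. Either generator turns these into $q\tau^n$, $p\tau^{n+1}$ and $-p\tau^n$ respectively. It follows that $\cS_u$ may also be moved from one argument of $D$ to the other.

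{\it Step 2}. Let $\theta(x)=(x)_\infty(\tau/x)_\infty$. By Ramanujan's sum, for $\tau<|x|<1$,
\[S_\zeta(x):=-\sum_{j\in\Z}\frac{\zeta\tau^j}{1+\zeta\tau^j}\,x^{-j}=-\frac{(\tau)_\infty^2\,\theta(-x/\zeta)}{\theta(-1/\zeta)\,\theta(x)}.\]
With circles $|z_i|=\tau^{1/16}$ and $|w_i|=\tau^{-1/16}$ define
\[I_k(\varphi)=\oint\!\!\oint K(z,w)K(w,z)\,\varphi\;dm(z)\,dm(w),\]
\[J_k^\zeta(\varphi)=\frac1{k!}\oint\!\!\oint\det\Big(\frac1{1-z_i/w_j}\Big)\,\varphi\,\prod_iS_\zeta(z_i/w_i)\,\frac{dz_i\,dw_i}{z_iw_i}.\]
If $\varphi$ is symmetric in $z$ and in $w$, we may replace $\prod S_\zeta$ by $1/k!$ times Frobenius's determinant
\be\det S_\zeta(z_i/w_j)=(-1)^k(\tau)_\infty^{2k}\,\frac{\theta(-U/\zeta)}{\theta(-1/\zeta)}\;
\frac{\prod_{i<j}(z_j/w_j)\,\theta(z_i/z_j)\,\theta(w_j/w_i)}{\prod_{i,j}\theta(z_i/w_j)}.\label{frob}\ee
(These two identities were used together in \cite{IS}.) Multiplying by Cauchy's determinant gives
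\be J_k^\zeta(\varphi)=I_k\Big(\varphi\,\frac{\theta(-\zeta/U)}{\theta(-\zeta)}\Big).\label{IJ}\ee

If $N,N'$ have width $d\ge1$, $k>4d$ and $|\zeta|=\tau^{1/2}$, then
\be|J_k^\zeta(e^{t\cE}W_NW_{N'})|\le\Big(\frac{Cd}\ep\Big)^{Cd^2}\Big(\frac{Ck}\ep\Big)^{Ck}\,\tau^{(k-4d-1)^2/16+k(N(-d)+N'(-d))/8}\,\sup|e^{t\cE}|,\label{rank}\ee
where $C$ is absolute when $\ep\le1$. To see this, use (a) and Cauchy's estimates. At the cost of the first factor they replace $W_NW_{N'}$ by $U^{N(-d)+N'(-d)}\prod H(z_i)/H(w_i)$, where $H(z)=(1+z)^{-2d}\prod(1+u_xz)$ has degree at most $4d$ and $|u_x-1|\le c\ep$. The matrix $H(z_i)H(w_j)^{-1}(1-z_i/w_j)^{-1}$ has entries at most $(C/\ep)^{Cd}$ and differs from the Cauchy matrix by a matrix of rank at most $4d$. Truncating the geometric series shows that the $(j+1)$st singular value of the Cauchy matrix is at most $Ck\tau^{j/8}/\ep$. Multiplying singular values gives (\ref{rank}). Integrating $\theta(-\zeta)$ times (\ref{IJ}) over $\zeta$ gives the same bound for $I_k$. We write $I=\sum_{k\ge0}I_k$.

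{\it Step 3}. We show that
\be D(N,N')=I(W_NW_{N'}).\label{zero}\ee
Apply $\cS_{u_1}\cdots\cS_{u_n}$ to the point mass at a wedge. The Taylor coefficients of total degree at most $n$ are signed measures on the height functions within $n$ jumps of the wedge. These height functions are indexed by the partitions of size at most $n$. By (\ref{sweep}), integrating $W$ against the coefficients gives, up to a common factor, all monomials of weight at most $n$ in the Taylor coefficients of $R(u)/R(1)$. There are equally many of these, and they are independent when $k\ge n$. So the coefficients span all such measures. By Step 1 and translation, it is therefore enough to prove (\ref{zero}) in the mean, when $N'$ is a wedge and $N$ comes from $N_{0,0}$ by $\cS_{u_1}\cdots\cS_{u_n}$.

For $u_j>1$ this $N$ is the height function of the stochastic six-vertex model with step initial condition. In row $j$ a lone path continues horizontally with probability $(u_j-1)/(u_j-\tau)$, and vertically with $\tau$ times that probability. Site $x$ is column $n+1-x$. (We may take $n\ge x$ by adding variables that tend to 1.) We use the known one-point formula for this model. For $u_j$ near 1 and small $\zeta$,
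\[\E\,\frac1{(-\zeta\tau^{N(x)})_\infty}=\sum_k\frac1{k!}\sum_{n_1,\ldots,n_k\ge1}\oint\det\Big(\frac1{1-\tau^{n_i}w_i/w_j}\Big)\prod_i(-\zeta)^{n_i}\frac{H(\tau^{n_i}w_i)}{H(w_i)}\frac{dw_i}{w_i},\]
where $H(w)=(1+w)^{x-n}\prod(1+u_jw)$ and $|w_i|=\tau^{-1/16}$. This is the moment formula of \cite{BP} summed as in \cite{BCS}; see also \cite{BBW} with \cite[Sec.~1.3]{D}.

Each sum over $n_i$ equals the integral against $S_\zeta$, as one checks on powers of $z_i$. So the right side is $\sum_kJ_k^\zeta\big(\prod H(z_i)/H(w_i)\big)$. Multiply by $\theta(-\zeta)$, and use (\ref{IJ}) together with
\[(\tau)_\infty\,\theta(-\zeta)=\sum_j\tau^{j(j-1)/2}\zeta^j,\qquad
\frac{(\tau)_\infty\,\theta(-\zeta)}{(-\zeta\tau^N)_\infty}=\sum_j\tau^{j(j-1)/2}\zeta^j\,(\tau^{N-j+1})_\infty.\]
The coefficient of $\zeta^j$ is the required identity for $N'=N_{-x,-j}$. Hadamard's inequality justifies taking coefficients in $\zeta$ and in the variables $u_j-1$.

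{\it Step 4}. A height function $n$ jumps from a wedge has $O(\sqrt{n+1})$ available jumps. So for bounded $f$ we have $|\cL^jf|\le C^j(n+j)^{j/2}$ there, and the number of jumps made by time $t$ has an exponential moment. Hence $\E f(N_t)=\sum t^j\cL^jf(N)/j!$. Applying this to (\ref{zero}), and using $\cL W=\cE W$ and (\ref{rank}), we obtain

{\bf Theorem 1}. For ASEP started from the height function $N$, and any height function $N'$,
\[\E\,D(N_t,N')=\sum_{k\ge0}I_k\big(e^{t\cE}\,W_NW_{N'}\big).\]

\head{IV. Arbitrary particles}

We first show that a product of wedge observables is an average of functions $D$.

Given $N$ and $y$, choose a site $x'$ to be the $i$th particle at or to the left of $y$, with probability $(1-\tau)\tau^{i-1}$. Independently choose $x''$ in the same way among the holes to the right of $y$. The leftover probabilities go to $x'=-\infty$ and $x''=\infty$. Let $N^*=N-1_{[x',x'')}$. If $|y|\le d$ this move preserves the width $d$. We claim that
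\[(1-\tau^{\Delta(y)})\,D(N,N')=\E\,D(N^*,N').\]
The product over descents to the right of $y$ keeps its mean. This follows by induction on the holes, from $(1-\tau)+\tau(1-\tau^{\Delta-1})=1-\tau^\Delta$. The rest of $D$ is $(\tau^{\Delta(y)+1})_\infty$ times the product of $1-\tau^{\Delta(x)}$ over ascents at sites $x\le y$. That product keeps its mean for the same reason, and the claim follows.

So for $j\ge N(y)$, multiplying $D$ by $1-\tau^{j+N'(-y)}$ amounts to making the move with probability $\tau^{j-N(y)}$. To multiply by $D(N_{y,c},N')$, take the factors $j=N(y),N(y)-1,\ldots,c+1$ first, if there are any, and then the remaining ones. The number of moves has all exponential moments. Thus for wedges $N^a=N_{y_a,c_a}$ with $-d\le y_1<\cdots<y_r\le d$ there is a random $N\le\min_aN^a$, of width $d$, such that
\be\E\,D(N,\cdot)=\prod_aD(N^a,\cdot).\label{mix}\ee
Evaluating at wedges gives $\E(\zeta\tau^{N(x)})_\infty=\prod_a(\zeta\tau^{N^a(x)})_\infty$ for $\zeta\in\tau^{\Z}$, and so for all $\zeta$. Comparing coefficients,
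\be\E\,\tau^{N(x)}=\sum_a\tau^{N^a(x)},\qquad\E\,\tau^{nN(x)}\le\tau^{-n^2/2}\Big(\sum_a\tau^{N^a(x)}\Big)^n.\label{mom}\ee

Next we compute $\E\,W_N$. For $|w_j|<|z_i|$ we have
\[K(z,w)\,W_N\prod_i(1+z_i)^d(1+w_i)^d=\sum b_{\kappa(-d)}P_{\kappa(-d)}(1/w)\prod_x\psi_{\kappa(x)/\kappa(x-1)}\;P_{\kappa(d)}(z)\,D(N,N').\]
The sum is over paths $\kappa(x)$, $|x|\le d$, and $N'$ is the height function of width $d$ with $N'(-x)=-\kappa_1(x)$. To verify this, sum from the left. The initial sum is (\ref{cauchy}). By (\ref{pieri}) an occupied site multiplies it by $\prod(1+z_i)$. An empty site acts by an operator which, by the transpose of (\ref{pieri}), multiplies every sum (\ref{cauchy}) by $\prod(1+w_i)$. After the power of $\prod z_i$ is removed, these operators are $A_{1,1}$ and $B_{1,1}$.

Now average over $N$ using (\ref{mix}). By (\ref{cauchy}), the factor $D(N^a,N')$ acts on $L^2(dm)$ with kernel $U^{c_a}K$. Hence
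\be\E\,W_N=W_{N^1}\star\cdots\star W_{N^r},\label{chain}\ee
where
\[(f\star f')(z,w)=\frac1{K(z,w)}\oint K(v,w)f(v,w)\,K(z,v)f'(z,v)\,dm(v)\]
over a circle separating the $w_j$ from the $z_i$. The left side of (\ref{chain}) continues the right side analytically to all $z_i,w_j\ne0,-1$.

Finally, $1_{N\ge m}=\sum_{j\ge0}c_j(\tau^{N-m-j+1})_\infty$, where $\sum c_jx^j=(\tau x)_\infty/(\tau)_\infty$. We insert this for each particle and apply (\ref{mix}) and Theorem 1. By (\ref{mom}) and $c_j=O(\tau^{j^2/2})$, the averaging costs at most $C^k\tau^{-k^2/64}$ in (\ref{rank}), so the sums may be interchanged. This gives

{\bf Theorem 2}. For $x_1<\cdots<x_r$ and any positive integers $m_1,\ldots,m_r$,
\[\mathbb P_Y\big(x_{m_a}(t)\le x_a,\ a=1,\ldots,r\big)=\sum_{k\ge0}I_k\big(e^{t\cE}\,W_Y\cdot(f_r\star\cdots\star f_1)\big),\]
where $f_a=U^{-m_a}R(1)^{x_a}\,(\tau/U)_\infty/(\tau)_\infty$, and $W_Y$ is (\ref{W}) for the height function of $Y$.

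\head{V. A uniform estimate for the eigenfunctions}

From now on $\ep$ is small. We write $z_i=\tau^{\la_i}$ and $w_i=\tau^{\mu_i}$, with imaginary parts in $[-\pi/\ep,\pi/\ep]$. A pair is {\it inner} if $\re\la<0<\re\mu$. A unit pair has the form $(\la,\mu)=(s+\frac12,s-\frac12)$. Put
\[g(x)=\tau^{N(x)-x/2},\qquad V(x+iy)=\frac{\ep^{-2}\sin^2(\ep y/2)}{\cos^2(\ep y/2)+\ep}\ge\frac{y^2}{20}.\]

Fix constants $L$, $C_1$ and $c_0>0$. We assume:
\begin{itemize}
\item $N$ has width $d\le5L/\ep^2$, and $\ep\sum_xg(x)\le\fm$ with $\fm\ge1$. Then also $g\le C\fm$.
\item $(z,w)$ consists of $l\le k$ inner pairs and $n\le C_1k$ unit pairs, where $1\le k\le\ep^{-8/3}$.
\item All real parts are at most $C_1$ in absolute value, and all $|1+z_i|,\,|1+w_i|\ge\ep^5$.
\end{itemize}
Constants $C$ may depend on $L,C_1,c_0$, but $C_0$ depends only on $L$. Using the inner pairs alone, define
\[\Theta=\frac{K(z,1/\bar z)^{1/2}\,K(1/\bar w,w)^{1/2}}{|K(z,w)|}.\]

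{\it Step 1}. Unit pairs with $|\tanh(\ep s/2)|\ge\frac12$ are removed by (\ref{row}). Each removal costs a factor $C\fm$ times
\[\big(1+C\ep/\min(|1+z_0|,|1+w_0|)\big)^{Cd}.\]
For a pair satisfying our assumptions the logarithm of this is $o(V(s))$, as one sees by treating $|\cos(\ep\,\im s/2)|\ge\ep$ and $<\ep$ separately. For any $s$ on the curve $|\tanh(\ep s/2)|=\frac12$ it is $O(1/\ep)=O(|s|)$. The removals leave $g(\pm d)$ unchanged and multiply $\fm$ by at most $\tau^{-n}$.

{\it Step 2}. Choose $\rho=C\sqrt k$ with $\rho^2\ge n$ and $\rho\ge4C_1+4$. In this step we suppose that the unit pairs have been moved, so that each $s_j$ satisfies $|\tanh(\ep s_j/2)|\le\frac12$ and either is real with $|s_j|\ge\rho$ or has $|\re s_j|=\rho^4$. We also suppose that no $s_i-s_j$, $i\ne j$, is an integer.

A {\it realization} of $(z,w)$ is a Hilbert space with operators $A_{\alpha,\beta},B_{\alpha,\beta}$ polynomial in $\alpha,\beta$, a vector $e$ and a functional $e'$, such that $e'(\sw e)=\langle\sw\rangle(z,w)$ for all words. The inner pairs are realized on $\cal H$, with $\|e\|\,\|e'\|=\Theta$. Given a realization, we realize $(z,w)$ with one more pair $(\tau u,u)$, $|u|<1$, on two copies of the space:
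\[\tilde A_{\alpha,\beta}=\begin{pmatrix}(\alpha+\beta/u)A_{\alpha,\beta}&0\\0&(\alpha+\beta/\tau u)A_{\alpha,\beta}\end{pmatrix},\]
\[\tilde B_{\alpha,\beta}=\begin{pmatrix}(\alpha+\beta u)B_{\alpha,\beta}&0\\(1-\tau)\beta u\,A_{\beta,\alpha}A_{1,-u}^{-1}A_{1,-\tau u}^{-1}&(\alpha+\beta\tau u)B_{\alpha,\beta}\end{pmatrix},\]
\[\tilde e=\Big(e,\ \prod_i(w_i-\tau u)^{-1}A_{1,-u}^{-1}e\Big),\qquad\tilde e'=(0,\ \Pi e'),\qquad\Pi=\prod_i(1-u/z_i)(w_i-\tau u).\]
To check this, conjugate the operators by $K$. The coefficient of the shift in $\Sigma_i$ becomes $\prod_j(z_i-w_j)/\prod_{j\ne i}(z_i-z_j)$. With $w_0=u$, the displayed matrices then give the action on $(f|_{z_0=u},\ \Pi^{-1}f|_{z_0=\tau u})$. For small $u$ the inverses are power series in letters, so the resulting identity holds in any realization. It extends by analytic continuation to those $|u|<1$ for which the inverses exist.

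This handles $\re s>0$. For $\re s<0$ we use the transposed construction. It interchanges $A$ with $B$ and $w$ with $1/z$, and has $u=1/z_0$.

We add the unit pairs in order of increasing $|\re s_j|$, and expand the matrices in the opposite order. Each expansion replaces a word by a sum of words, one for each place at which we pass between the two components. Call this passage the {\it flip}. A flip in the first construction does one of three things:
\begin{itemize}
\item It replaces $B_{\alpha,\beta}$ by $F=A_{\beta,\alpha}A_{1,-u}^{-1}A_{1,-\tau u}^{-1}$, with prefactor $\Pi$.
\item It replaces $B_{\alpha,\beta}^{-1}$ by $B_{\alpha,\beta}^{-1}FB_{\alpha,\beta}^{-1}$, with prefactor $\Pi$.
\item It appends $A_{1,-u}^{-1}$ at the end, with prefactor $\prod(1-u/z_i)$.
\end{itemize}
Define the {\it value} at $v$ of $A_{\alpha,\beta}$ to be $\alpha+\beta/v$, that of $B_{\alpha,\beta}$ to be $\alpha+\beta v$, and that of a prefactor to be its $i$th factor at $z_i=w_i=v$. The point is that {\it a flip does not change the product of the values}.

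We first bound the scalar coefficients. A unit pair contributes the values of the letters at $w_0$ on one side of its flip and at $z_0$ on the other. Suppose the flip is at a letter descended from site $x$ (or at the end $x=\pm d$). If everything descended from sites $\le x$ were evaluated at $w_0$ and the rest at $z_0$, the product with the normalization in (\ref{W}) would be
\[g(x)\,(\tau^{-1/2}\xi)^{-x}=O\big(g(x)\,e^{C|s_j|}\big).\]
The true coefficient differs from this in two ways. There are ratios of the values at $w_0$ and $z_0$ of letters and prefactors created by earlier flips. There is also the relative size of the flip itself, which is $O(\ep)$ at an original letter and at most one plus such a ratio at a created letter. Only $O(n)$ letters and prefactors are ever created, and their values have zeros and poles only at $0,-1,\infty$ and the points $\tau^{s_i\pm1/2}$. So all the ratios together contribute at most $\exp(Cn\Lambda+C\ep n^2)$, where
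\[\Lambda=\max_i\sum_{j\ne i}\ \sum_{m=-1}^1\log\Big(1+\frac C{|s_i-s_j+m|}\Big).\]
Summing over the position of one flip gives at most $C\ep\sum g+Cn\max g\le Cn\fm$.

We next bound a final word, as an operator on $\cal H$. Suppose all $s_j$ are real. Each letter that is not an inverse and does not have indices $(1,1)$ has indices $(1,-a)$ or $(-a,1)$. It stands next to its own inverse letter of the same kind with indices $(1,-b)$, where $0<a\le b<1$. This holds when the letter is created, because of the order of expansion, and later flips preserve it. So the word is a product of blocks whose values have moduli
\[|1+v|,\qquad|1-bv|^{-1},\qquad|1-av|/|1-bv|\]
on the unit circle. Each of these is largest at $v=1$. By (\ref{norm}) the norm of the word is at most the $l$th power of its value at 1. Since flips preserve values, this bound times the prefactors at $z_i=w_i=1$ is $4^{dl}$.

Restoring the true inner variables in the prefactors costs, for each unit pair and each inner variable $\la$, a factor at most $\exp(C/\rho+2(\im\la)^2/\rho^2)$. The normalization in (\ref{W}) for an inner pair has modulus
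\[4^{-d}\,g(d)^{\re\la}\,g(-d)^{-\re\mu}\,|\cosh(\ep\la/2)\cosh(\ep\mu/2)|^{-d},\]
and $|\cosh(\ep\la/2)|^{-d}\le e^{C_0V(\la)}$.

If some $s_j$ lie on the lines $|\re s|=\rho^4$, then $a,b$ may be complex, still with $|a|\le|b|$. All ratios $|1-b|/(1-|b|)$ are then at most $r=C\max|s_j|/\rho^4$. The supremum of each block exceeds its value at 1 by a factor at most $3r^2$, and each factor of a prefactor costs at most an additional constant. Since $nl\le C\rho^4$, the additional loss is at most $\exp(C\sum|s_j|)$.

Altogether, with
\[G=\Theta\prod_{\rm inner}g(d)^{\re\la_i}\,g(-d)^{-\re\mu_i}\,e^{C_0V(\la_i)+C_0V(\mu_i)},\]
we have shown that
\be|W_N|\le G\,(Cn\fm)^n\exp\Big(C\sum|s_j|+Cn\Lambda+C\ep k^2+Ck^2/\rho\Big).\label{far}\ee

{\it Step 3}. Now take unit pairs satisfying the original assumptions. For each one with $|\tanh(\ep s_j/2)|<\frac12$, independently choose $\rho_j$ uniformly in $[\rho,2\rho]$. Let $s_j'$ be the point where Brownian motion from $s_j$ leaves the domain
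\[\big\{|\tanh(\ep s/2)|<\tfrac12,\ |\re s|<\rho^4\big\}\setminus\big\{s\ {\rm real},\ |s|\ge\rho_j\big\}.\]
Since $\log|W_N|$ is subharmonic in each $s_j$, it is at most its mean at the points $s_j'$. There Steps 1 and 2 apply.

The map $s=\rho_j\sin v$ takes the strip $|\re v|<\pi/2$ to the slit plane, and the starting point has $|\re v|\le\pi/6$. So the exit density on the slits is $O((s^2-\rho_j^2)^{-1/2})$, which is $O(1/\rho)$ after averaging over $\rho_j$. The density on the vertical lines is also $O(1/\rho)$. The same map shows that the path reaches $|s|=r$ with probability $O((|s_j|+\rho)/r)$. From any point, the expected further displacement is $O(\rho^4)$. Therefore
\[\E|s_j'|\le C(|s_j|+\rho)\log\rho,\qquad\E\Lambda\le Ck\rho^{-1}\log\rho.\]
For the second estimate, condition on $s_i'$. By independence and the density bound, the exponential of $1/10$ of the $i$th sum in $\Lambda$ has mean at most $\exp(Cn\rho^{-1}\log\rho)$. Then sum over $i$ and use Jensen's inequality.

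Finally, $C|s_j|\log\rho\le\frac12c_0V(s_j)+C\log^2\rho$, and $\ep k^2\le k^{13/8}$. The remaining terms from (\ref{far}) are $O(k^{3/2}\log(k+1))$. We have proved

{\bf Theorem 3}. Under the assumptions at the beginning of this section, for all sufficiently small $\ep$,
\[|W_N|\le G\;\fm^n\exp\Big(c_0\sum_jV(s_j)+Ck^{13/8}\Big).\]

\head{VI. A uniform estimate for the series}

Fix $T>0$ and set $h=\lfloor2T/\ep^3\rfloor$, $t=4h/\gamma$ and $\zeta=\tau^{1/2}$. Let $\chi$ be an independent integer with $\mathbb P(\chi=j)$ proportional to $\tau^{j^2/2}$. By Theorem 1, (\ref{IJ}) and (\ref{rank}),
\be\E\,D(N_t-h-\chi,N')=\sum_kF_k,\qquad F_k=J_k^\zeta\big(e^{t\cE}U^{-h}W_NW_{N'}\big).\label{F}\ee
Here $e^{t\cE}U^{-h}=\prod e^{\phi(\la_i)-\phi(\mu_i)}$, where $\phi(\la)=h(\ep\la-2\tanh(\ep\la/2))$. This odd function tends to $T\la^3/6$. For $x>0$ bounded and $\ep$ small,
\be\re\phi(x+iy)=\phi(x)-\frac{2h\tanh(\ep x/2)\sin^2(\ep y/2)}{\sinh^2(\ep x/2)+\cos^2(\ep y/2)}\le C-Tx\,V(iy).\label{phi}\ee

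We move each pair of contours to $\re\la=-\re\mu=M+\frac14$, for an integer $M$ to be chosen. The only poles crossed are those of $S_\zeta$ at $\la-\mu=j$, $1\le j\le2M$, with residues $(-\zeta)^j$. In the residue terms we place $\mu$ on $\re\mu=-\frac12$. So $F_k$ is a sum of at most $C^k$ integrals, each having $l$ {\it long} pairs on the new contours and $k-l$ {\it short} pairs $(\mu+j,\mu)$. By (a), a short pair is equivalent to $j$ unit pairs.

Let $k\le\ep^{-8/3}$, and let $N$ and $N'$ satisfy the first assumption of Sec.~V, with $g(\pm d)\ge a$ for both, where $a\le1$. Put
\[p_j=\sum_{\rm long}\big(e^{ij\ep\,\im\la_i}-e^{ij\ep\,\im\mu_i}\big).\]

{\it Step 1}. Replace each long $\la_i$ by the exit point of an independent Brownian motion from the strip $M<\re\la+1/2k<M+1$. Do the same for each long $\mu_i$ with the mirror image of this strip. Each long pair is now equivalent to an inner pair with real parts $\mp1/2k$, together with unit pairs. For such inner pairs,
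\[\log\Theta=\sum_{j\ge1}\frac{\tau^{j/k}\,|p_j|^2}{2j(1-\tau^j)}\]
with $p_j$ evaluated at the new points. The vertical displacements have characteristic function $\cosh((\frac14-\frac1{2k})x)/\cosh(x/2)$, which is at most
\[\beta(x)=\cosh(x/4)/\cosh(x/2).\]
The variances of the new $p_j$ contribute $O(k\log(k+1))$ to $\E\log\Theta$. The mean of each new $V$ is at most an absolute constant times $V+1$. So subharmonicity and Theorem 3, with $c_0$ small, give at the original points
\be\log|W_NW_{N'}|\le\sum_j\frac{\beta(j\ep)^2|p_j|^2}{j(1-\tau^j)}+C_0\sum_{\rm long}V+\frac T4\sum V+Ck^{13/8}+\log\frac{\fm^{Ck}}{a^2}.\label{WW}\ee
The sums of $V$ are over both $\la_i$ and $\mu_i$. Since $C_0$ does not depend on $M$, we may and do choose $M$ with $T(M-1)>C_0$.

{\it Step 2}. Symmetrize $\prod S_\zeta$ over the long pairs. Because $S_\zeta(\tau x)=-\zeta S_\zeta(x)$, we may use (\ref{frob}) with $|z_i/w_j|=\tau^{1/2}$. For $|x|=1$, the classical inequality $|\vartheta_1|\le\vartheta_4$ for Jacobi's theta functions says that $|\theta(x)|\le\tau^{-1/8}|\theta(\tau^{1/2}x)|$. Also
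\[\log|\theta(\tau^{1/2}x)|=-2\sum_j\frac{\tau^{j/2}\,\re x^j}{j(1-\tau^j)},\qquad\frac{(\tau)_\infty^2}{(\tau^{1/2})_\infty^2}\le\frac C\ep.\]
Hence
\be\ep^l\,|\det S_\zeta(z_i/w_j)|\le\exp\Big(Ck^{13/8}-\sum_j\frac{\tau^{j/2}|p_j|^2}{j(1-\tau^j)}\Big).\label{sine}\ee
To compare this with (\ref{WW}), observe that for some absolute $\sigma\in(0,1)$ and all $x>0$,
\be\frac{\beta(x)^2-e^{-x/2}}{1-e^{-x}}=\frac{1-\frac12e^{-x/2}\tanh(x/4)}{2\cosh^2(x/2)}\le\frac{e^{-\sigma x}}2.\label{sig}\ee

{\it Step 3}. Let $[s]=(2/\ep)\sinh(\ep s/2)$, so that $|[x+iy]|^2=[x]^2+|[iy]|^2$. Up to a factor $C^k$, the Cauchy determinant in $F_k$ has modulus
\[\ep^{-k}\prod_{i<j}\big|[\la_i-\la_j][\mu_i-\mu_j]\big|\Big/\prod_{i,j}\big|[\la_i-\mu_j]\big|.\]
The factors linking a long pair to a short one have product at most 1. Those linking two short pairs have product at most $|[iy]/[1+iy]|$, where $y=\im(\mu_i-\mu_j)$. In the part involving only long pairs we decrease $\re(\la_i-\mu_j)$ to $\sigma$. Expanding $\log|[\sigma+iy]|$ in a Fourier series then bounds that part by
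\[C^l\exp\Big(-\sum_j\frac{\tau^{\sigma j}|p_j|^2}{2j}\Big)\prod_{i<j}\Big|\frac{[\mu_i-\mu_j]}{[\sigma+\mu_i-\mu_j]}\Big|.\]

By (\ref{sig}) the terms in $p_j$ now have a nonpositive sum. The powers of $\ep$ cancel those in the differentials. Using (\ref{phi}), the integrand is at most
\be a^{-2}\,\fm^{Ck}\exp\Big(Ck^{13/8}-cQ-c\sum\big((\im\la_i)^2+(\im\mu_i)^2\big)\Big),\label{int}\ee
where $Q$ counts the $i<j$, both long or both short, with $|\mu_i-\mu_j|\le1$. One of the two types has at least $k/2$ members. Either $k/4$ of them have $|\im\mu_i|>k^{1/3}$, or $Q\ge ck^{5/3}-k$. Since $5/3>13/8$, we obtain

{\bf Theorem 4}. Suppose that $N$ and $N'$ have width $d\le5L/\ep^2$ and satisfy $\ep\sum g\le\fm$ and $g(\pm d)\ge a$, where $a\le1\le\fm$. For small $\ep$ and $k\le\ep^{-8/3}$, the terms of (\ref{F}) satisfy
\[|F_k|\le C\,a^{-2}\,\fm^{Ck}\,e^{-ck^{5/3}},\]
with $C,c>0$ depending only on $L$ and $T$.

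For $k>\ep^{-8/3}$ we can use (\ref{rank}), because $d^2\log(1/\ep)$ and $k/\ep$ are then $o(\ep k^2)$.

\head{VII. The weakly asymmetric limit}

Let $\cal A$ be the class of measures $\om=\sum a_i\delta_{Y_i}$ with $-L=Y_1<\cdots<Y_r=L$ and all $a_i>0$. For such a measure take $y_i$ to be the integer nearest $4Y_i/\ep^2$, with $d=y_r=-y_1$. Choose $c_i$ so that $\tau^{c_i-y_i/2}\to a_i$, and let $N$ be the random height function of (\ref{mix}). Construct $N'$ independently from a second measure $\om'\in\cal A$.

{\it Step 1}. The functions $W$ for the individual wedges tend to the functions
\[\Psi_{a\delta_Y}(\la,\mu)=\prod_ia^{\la_i-\mu_i}\,e^{-Y(\la_i^2-\mu_i^2)/2}.\]
Write $K$ and $dm$ in terms of $\Gamma_\tau(s)=(1-\tau)^{1-s}(\tau)_\infty/(\tau^s)_\infty$. The constants cancel, and the product $\star$ tends to
\be(f\star f')(\la,\mu)=\frac1{k!\prod_{i,j}\Gamma(\mu_j-\la_i)}\int\frac{\prod_{i,j}\Gamma(\mu_j-v_i)\,\Gamma(v_j-\la_i)}{\prod_{i\ne j}\Gamma(v_i-v_j)}\,f(v,\mu)f'(\la,v)\,dv,\label{star}\ee
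taken over a vertical line with the $\la_i$ on its left and the $\mu_j$ on its right. Thus, when all pairs are inner,
\[\E\,W_N\to\Psi_\om:=\Psi_{a_1\delta_{Y_1}}\star\cdots\star\Psi_{a_r\delta_{Y_r}}.\]
The convergence is dominated. Indeed $|\Gamma_\tau(x+iy)|\le\Gamma_\tau(x)$ for $x>0$, $|\Gamma_\tau(iy)|^{-1}\le Ce^{C|y|}$, and each integration variable carries a factor $|\cosh(\ep v/2)|^{y_{i+1}-y_i}\le Ce^{-c(\im v)^2}$.

By (\ref{mom}) and Minkowski's inequality we may take $\fm$ with $\E\,\fm^n\le C^n\tau^{-n^2/2}$. Also $g(-d)\ge a_1-o(1)$ and $g(d)\ge a_r-o(1)$. Every pair is equivalent to an inner pair together with unit pairs, so Theorem 3 shows that $\E\,W_N$ is locally bounded on $\mathbb C^{2k}$. By Vitali's theorem $\Psi_\om$ is entire and the convergence holds everywhere. The function $\Psi_\om$ inherits the bound of Theorem 3, with $V(x+iy)=y^2/4$ and with $a_1,a_r$ in place of $g(-d),g(d)$.

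We have $\ep S_\zeta(\tau^s)\to-\pi/\sin\pi s$. Define
\[\int f\,d\nu=\sum_{j=1}^{2M}(-1)^j\!\!\int\limits_{\re\mu=-1/2}\!\!f(\mu+j,\mu)\,d\mu\ -\!\!\iint\limits_{\re\la=-\re\mu=M+1/4}\!\!\frac{\pi f(\la,\mu)}{\sin\pi(\la-\mu)}\,d\la\,d\mu,\]
with all lines directed upward. By (\ref{int}) and dominated convergence, $\E F_k$ tends to
\be F_k(\om,\om')=\frac1{k!}\int\det\Big(\frac1{\la_i-\mu_j}\Big)\Psi_\om(\la,\mu)\,\Psi_{\om'}(\la,\mu)\prod_ie^{T(\la_i^3-\mu_i^3)/6}\,d\nu(\la_i,\mu_i).\label{Fk}\ee
Theorem 4 gives $\E|F_k|\le Ce^{-ck^{5/3}}$ for $k\le\ep^{-8/3}$. For larger $k$, (\ref{rank}), (\ref{mom}) and $|e^{t\cE}U^{-h}|\le C^k$ give $\E|F_k|\le e^{-c\ep k^2}\le e^{-ck^{13/8}}$. So we may take the limit of (\ref{F}) term by term.

{\it Step 2}. For the left side of (\ref{F}) set
\[Z_\ep(T,X)=\ep^{-1}\tau^{N_t(x)-x/2}\,e^{(1-2\sqrt{pq})t},\qquad X=\ep^2x/4.\]
Its mean solves the discrete heat equation. We use two results of \cite{BG,ACQ}, in the form stated in \cite[Sec.~1]{CST}.
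\begin{itemize}
\item Suppose $Z_\ep(0,\cdot)$ converges in law. Suppose also that, uniformly in $\ep$ and in every $L^n$, it is bounded and H\"older of each order less than $\frac12$, up to factors $e^{C|X|}$. Then $Z_\ep$ converges in law to the solution of (\ref{she}) with the limiting initial data.
\item From a wedge, $Z_\ep$ satisfies these bounds at each positive time, and converges to the solution with delta initial data.
\end{itemize}

Couple $N_t$ with the processes from the individual wedges by common clocks. This preserves the order of height functions. Let $Z_\ep^i$ be their transforms. Then $Z_\ep\ge\max Z_\ep^i$, and $\E Z_\ep=\sum\E Z_\ep^i$ by (\ref{mom}). Restarting at a small time $T_0$ from $\max Z_\ep^i$ therefore changes $Z_\ep(T,X)$ in $L^1$ by at most
\[C\sum_{i<j}\int\min\big(\E Z_\ep^i(T_0,Y),\,\E Z_\ep^j(T_0,Y)\big)\,dY,\]
which tends to zero as $\ep\to0$ and then $T_0\to0$.

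The maximum satisfies the required bounds. So along a subsequence the restarted process converges to $\int\max_iZ^i(T_0,Y)\,{\cal Z}(T_0,Y;T,X)\,dY$, where $\cal Z$ is an independent Green's function of (\ref{she}). It is continuous, almost surely and in $L^2$ \cite{AKQ}. Replacing the maximum by the sum makes the same small error. The $i$th summand, jointly with ${\cal Z}(T_0,\cdot\,;T,\cdot)$, is distributed as $a_i{\cal Z}(0,Y_i;T,X)$. So it is within $o(1)$ in $L^2$ of $a_i{\cal Z}(T_0,Y_i;T,X)$. Hence the finite-dimensional distributions of $Z_\ep(T,\cdot)$ converge to those of the solution with $Z(0,\cdot)=\om$.

Now $(1-2\sqrt{pq})t=\ep h-T/24+o(1)$, $\ep\chi\to0$ in probability, and $(\ep x)_\infty\to e^{-x}$. Applying (\ref{mix}) to $N'$, we conclude that for $\om,\om'\in\cal A$,
\be\E\exp\Big(-e^{T/24}\int Z(T,-X)\,\om'(dX)\Big)=\sum_{k\ge0}F_k(\om,\om').\label{main}\ee

\head{VIII. General initial data}

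None of our constants depends on the number of atoms or on their spacing. It remains to remove the dependence on the two end atoms, and to identify $\Psi_\om$ for general $\om$.

{\it Step 1}. Let $\om\in\cal A$, and write $\Psi^{a,b}$ for the function belonging to $\om+a\delta_{-L}+b\delta_L$. From (\ref{star}) and the identity $\sum_i\prod_j(\mu_i-v_j)/\prod_{j\ne i}(\mu_i-\mu_j)=\sum_i(\mu_i-v_i)$ we get
\[\partial_a\Psi^{a,b}(\la,\mu)=-\sum_ie^{L(\mu_i+1/2)}\,\frac{\prod_j(\mu_i-\la_j)}{\prod_{j\ne i}(\mu_i-\mu_j)}\;\Psi^{a,b}(\la;\ldots,\mu_i+1,\ldots).\]
There is a mirror formula for $\partial_b$, with $\la_i-1$. Moreover
\[\Psi_\om=\int_0^1\!\!\int_0^1\big(1-(1-a)\partial_a\big)\big(1-(1-b)\partial_b\big)\Psi^{a,b}\,da\,db.\]

We repeat Step 1 of Sec.~VI for $\Psi_\om$, and in addition translate each short pair by an independent uniform point of the circle of radius $\frac18$. At the new points we apply the formulas just displayed. Each shift with a nonzero coefficient merely deletes a unit pair. So every term obeys the bound of Theorem 3 with the same $\Theta$. Since the inner real parts are $\mp1/2k$, the end atoms contribute at most $(ab)^{-1/2}$, which is integrable.

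The numerators of the coefficients contribute $O(k\log(C+\max|\im\la_i|+\max|\im\mu_i|))$ to the logarithm, which is absorbed in (\ref{WW}). The denominators contribute $O(k)$ in the mean, by the argument used for $\Lambda$. Thus the $\ep\to0$ forms of (\ref{WW}) and (\ref{int}) hold without the factor $a^{-2}$, uniformly over all measures in $\cal A$ of bounded mass.

{\it Step 2}. Let $\psi_\mu(x)$, $x\in\mathbb R^k$, be the class-one Whittaker function, which is $e^{\mu x}$ when $k=1$. We need the following facts \cite{O,OSZ}.
\begin{itemize}
\item $|\psi_\mu|\le\psi_{\re\mu}$.
\item The semigroup generated by $\frac12\sum\partial_{x_i}^2-\sum e^{x_{i+1}-x_i}$ multiplies $\psi_\mu$ by $e^{y\sum\mu_i^2/2}$ in time $y$.
\item The Plancherel measure of the $\psi_v$, $v$ imaginary, is $dv\big/\big(k!\prod_{i\ne j}\Gamma(v_i-v_j)\big)$.
\item $\int e^{-ae^{x_1}}\psi_\mu\psi_{-\la}\,dx=a^{\sum(\la_i-\mu_i)}\prod_{i,j}\Gamma(\mu_j-\la_i)$ when all pairs are inner.
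\end{itemize}
For any nonzero finite positive measure $\om$ on $[-L,L]$, and inner pairs, define
\be\Psi_\om(\la,\mu)=\frac{e^{-L\sum(\la_i^2+\mu_i^2)/2}}{\prod_{i,j}\Gamma(\mu_j-\la_i)}\int_{\mathbb R^k}\psi_\mu(x)\;\E_x\Big[\psi_{-\la}({\sf B}(L))\,e^{-\sum_i\int_{-L}^Le^{{\sf B}_{i+1}-{\sf B}_i}dy-\int e^{{\sf B}_1}d\om}\Big]dx,\label{FK}\ee
where $\sf B$ is a Brownian motion in $\mathbb R^k$ with ${\sf B}(-L)=x$. By the listed facts this agrees with (\ref{star}) on $\cal A$.

If $\om$ has mass $m$, Jensen's inequality gives $e^{-\int e^{{\sf B}_1}d\om}\le m^{-1}\int e^{-me^{{\sf B}_1}}d\om$. So the integrand in (\ref{FK}) has a majorant whose integral is explicit. Both the majorant and its integral are continuous under weak convergence of $\om$, and therefore so is (\ref{FK}).

For $\om\in\cal A$ and $(\la,\mu)$ in a compact set, consider $\Psi_\om(\la+s,\mu-s)$ on a wide strip $|\re s|\le r$. By Theorem 3 it is $O(e^{C|s|^2})$ there. This bound is uniform in $\om$ on both edges, provided the mass stays in a compact subset of $(0,\infty)$. On the left edge this follows from the majorant. On the right edge it follows from Step 1, using exit strips whose sides are at distance at least 1 from the starting points. By the three-lines theorem these $\Psi_\om$ are locally bounded on $\mathbb C^{2k}$.

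Every $\om$ is a weak limit of measures in $\cal A$. By Vitali's theorem (\ref{FK}) extends to an entire function, and the approximating functions converge to it everywhere. By Step 1 the right side of (\ref{main}) converges. The left side converges because $\cal Z$ is continuous. We have arrived at

{\bf Theorem 5}. Let $T>0$, and let $\om$ and $\om'$ be any nonzero finite positive measures on $[-L,L]$. Let $Z$ solve (\ref{she}) with $Z(0,\cdot)=\om$. The functions (\ref{FK}) extend to entire functions, and for every integer $M\ge M_0(L,T)$,
\[\E\exp\Big(-e^{T/24}\int Z(T,-X)\,\om'(dX)\Big)\]
\[=\sum_{k\ge0}\frac1{k!}\int\det\Big(\frac1{\la_i-\mu_j}\Big)\Psi_\om(\la,\mu)\,\Psi_{\om'}(\la,\mu)\prod_{i=1}^ke^{T(\la_i^3-\mu_i^3)/6}\,d\nu(\la_i,\mu_i),\]
with $\nu$ as in Sec.~VII. The $k$th term is $O(e^{-ck^{5/3}})$, uniformly over measures on $[-L,L]$ of bounded mass.

When $\om'$ is a finite sum of point masses, this is the joint Laplace transform of the solution at finitely many points. When both measures are single point masses the functions $\Psi$ factor over the pairs, and the series is the Fredholm determinant of \cite{ACQ,SS}. For initial measures without compact support the left side is the monotone limit of the series for their restrictions to $[-L,L]$. We do not claim that this last limit can be taken term by term.

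\begin{thebibliography}{99}\small
\bibitem{ACH} A.~Aggarwal, I.~Corwin and M.~Hegde, KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
\bibitem{AKQ} T.~Alberts, K.~Khanin and J.~Quastel, The continuum directed random polymer, J.~Stat.\ Phys.\ {\bf154} (2014).
\bibitem{ACQ} G.~Amir, I.~Corwin and J.~Quastel, Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions, Comm.\ Pure Appl.\ Math.\ {\bf64} (2011).
\bibitem{BG} L.~Bertini and G.~Giacomin, Stochastic Burgers and KPZ equations from particle systems, Comm.\ Math.\ Phys.\ {\bf183} (1997).
\bibitem{BBW} A.~Borodin, A.~Bufetov and M.~Wheeler, Between the stochastic six vertex model and Hall--Littlewood processes, arXiv:1611.09486.
\bibitem{BC} A.~Borodin and I.~Corwin, Macdonald processes, Probab.\ Theory Related Fields {\bf158} (2014).
\bibitem{BCFV} A.~Borodin, I.~Corwin, P.~Ferrari and B.~Vet\H o, Height fluctuations for the stationary KPZ equation, Math.\ Phys.\ Anal.\ Geom.\ {\bf18} (2015).
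\bibitem{BCS} A.~Borodin, I.~Corwin and T.~Sasamoto, From duality to determinants for $q$-TASEP and ASEP, Ann.\ Probab.\ {\bf42} (2014).
\bibitem{BP} A.~Borodin and L.~Petrov, Higher spin six vertex model and symmetric rational functions, Selecta Math.\ {\bf24} (2018).
\bibitem{BW} A.~Borodin and M.~Wheeler, Spin $q$-Whittaker polynomials, Adv.\ Math.\ {\bf376} (2021).
\bibitem{CGW} L.~Cantini, J.~de Gier and M.~Wheeler, Matrix product formula for Macdonald polynomials, J.~Phys.~A {\bf48} (2015).
\bibitem{CD} I.~Corwin and E.~Dimitrov, Transversal fluctuations of the ASEP, stochastic six vertex model, and Hall--Littlewood Gibbsian line ensembles, Comm.\ Math.\ Phys.\ {\bf363} (2018).
\bibitem{CST} I.~Corwin, H.~Shen and L.-C.~Tsai, ASEP$(q,j)$ converges to the KPZ equation, Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.\ {\bf54} (2018).
\bibitem{D} E.~Dimitrov, Two-point convergence of the stochastic six-vertex model to the Airy process, Comm.\ Math.\ Phys.\ {\bf398} (2023).
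\bibitem{IS} T.~Imamura and T.~Sasamoto, Fluctuations for stationary $q$-TASEP, Probab.\ Theory Related Fields {\bf174} (2019).
\bibitem{LL} Y.~Liao and Z.~Liu, Multipoint distributions of the KPZ fixed point with compactly supported initial conditions, arXiv:2509.03246.
\bibitem{M} I.~G.~Macdonald, {\it Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford, 1995.
\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik, The KPZ fixed point, Acta Math.\ {\bf227} (2021).
\bibitem{O} N.~O'Connell, Directed polymers and the quantum Toda lattice, Ann.\ Probab.\ {\bf40} (2012).
\bibitem{OSZ} N.~O'Connell, T.~Sepp\"al\"ainen and N.~Zygouras, Geometric RSK correspondence, Whittaker functions and symmetrized random polymers, Invent.\ Math.\ {\bf197} (2014).
\bibitem{PS} S.~Prolhac and H.~Spohn, The one-dimensional KPZ equation and the Airy process, arXiv:1101.4622.
\bibitem{QS} J.~Quastel and S.~Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, J.~Amer.\ Math.\ Soc.\ {\bf36} (2023).
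\bibitem{SS} T.~Sasamoto and H.~Spohn, Exact height distributions for the KPZ equation with narrow wedge initial condition, Nuclear Phys.~B {\bf834} (2010).
\bibitem{TW1} C.~A.~Tracy and H.~Widom, Integral formulas for the asymmetric simple exclusion process, Comm.\ Math.\ Phys.\ {\bf279} (2008).
\bibitem{TW2} C.~A.~Tracy and H.~Widom, Formulas for joint probabilities for the asymmetric simple exclusion process, J.~Math.\ Phys.\ {\bf51} (2010), arXiv:1003.3431.
\end{thebibliography}
\end{document}
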